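# Poisson–Dirichlet laws for weighted random loops on the complete graph, via coagulation–fragmentation duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the mean-field Poisson–Dirichlet conjecture for the loop representations of quantum spin systems. For every loop weight θ > 0, above an explicit threshold, the macroscopic loops on the complete graph converge to PD(θ) if all links are crosses and to PD(θ/2) otherwise. This includes the quantum Heisenberg ferromagnet (θ = 2). We also prove that PD(θ) is the unique invariant law of the split–merge chain for every θ > 0. Both proofs establish an asymptotic duality between coagulation and fragmentation, and identify the limit through a random recursive tree.

## 1. Introduction

### 1.1 Random loops

Fix $\beta,\theta>0$ and $u\in[0,1]$. A *link* is a triple $(\{x,y\},t,\kappa)$, where $x\ne y$ are in $[n]$, $t\in\mathbb R/\mathbb Z$, and the type $\kappa$ is a cross $\times$ or a bar $\parallel$. Put $u_\times=u$ and $u_\parallel=1-u$. Under $\mathbb P$, the configuration $\omega$ is a Poisson process of links with intensity $(\beta/n)u_\kappa\,dt$ for each pair and type.

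Move vertically on $[n]\times\mathbb R/\mathbb Z$. On meeting a link, jump to its other endpoint, keeping the direction at a cross and reversing it at a bar. This decomposes the space into loops. Let $\ell(\omega)$ be their number, and define
$$\mathbb P_\theta(d\omega)\propto\theta^{\ell(\omega)}\,\mathbb P(d\omega).$$
Call the points $(x,0)$ *marks*. The *size* of a loop is its number of marks. Let $L_1\ge L_2\ge\cdots$ be the sizes, padded with zeros.

For $u=1$ these are the cycle lengths of the cycle-weighted interchange process. The case $u=1$, $\theta=2$ is Tóth's representation of the spin-½ Heisenberg ferromagnet [T2]. Other parameters represent the XXZ and related models [AN, U].

Goldschmidt, Ueltschi and Windridge [GUW] and Ueltschi [U] conjectured that macroscopic loops in such models have Poisson–Dirichlet sizes. On the complete graph the best previous results are the following.

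* For $\theta=1$, Schramm [S] proved convergence to PD(1) when $u=1$. Björnberg, Kotowski, Lees and Miłoś [BKLM] proved convergence to PD(½) when $u<1$.
* For $u=1$, the critical point is known for $\theta=2$ [T1, Pe, AK] and for all integers $\theta\ge2$ [Bj2]. For real $\theta>1$, large cycles are known to occur at sufficiently large $\beta$ [Bj1].
* For integer weights coming from spin systems, Björnberg, Fröhlich and Ueltschi [BFU] showed that certain generating functions of the loop sizes have the predicted limits.

To my knowledge, convergence to a Poisson–Dirichlet law was not known for any $\theta\neq1$.

Put
$$\beta_c=\theta\quad(\theta\le2),\qquad \beta_c=2\,\frac{\theta-1}{\theta-2}\log(\theta-1)\quad(\theta>2).$$
Let $z=0$ if $\beta\le\beta_c$. Otherwise let $z$ be the largest root in $(0,1)$ of
$$e^{\beta z}=\frac{1+(\theta-1)z}{1-z}.$$

**Theorem 1.** *Let $\beta,\theta>0$ and $u\in[0,1]$. If $\theta>2$, assume $\beta\ne\beta_c$. Under $\mathbb P_\theta$, as $n\to\infty$,*
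$$(L_1/n,L_2/n,\dots)\longrightarrow z\,(X_1,X_2,\dots)$$
*in finite-dimensional distributions, where $X\sim\mathrm{PD}(\theta)$ if $u=1$ and $X\sim\mathrm{PD}(\theta/2)$ if $u<1$.*

The excluded point is the first-order transition itself. We do not treat that point, or the conjecture on lattices.

### 1.2 The split–merge chain

Let $\Delta=\{p_1\ge p_2\ge\dots\ge0:\sum p_i=1\}$, with the product topology. Fix $q_m,q_s\in(0,1]$ and put $\theta=q_s/q_m$. At each step make two independent size-biased picks. If they are different parts, merge them with probability $q_m$. If they are the same part, split it uniformly with probability $q_s$.

Mayer-Wolf, Zeitouni and Zerner [MZZ] proved that PD(θ) is invariant, and is the only invariant law in a class of "analytic" laws. Diaconis, Mayer-Wolf, Zeitouni and Zerner [DMZZ] proved full uniqueness for $\theta=1$, which was Vershik's conjecture. Schramm [S] gave another proof, and uniqueness for $\theta\le1$ appears in [GUW, §7]. We remove the restriction on $\theta$.

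**Theorem 2.** *For every $\theta>0$ and every initial state $p(0)\in\Delta$, the measures $T^{-1}\sum_{j=1}^T\mathrm{Law}(p(j))$ converge weakly to $\mathrm{PD}(\theta)$. In particular, $\mathrm{PD}(\theta)$ is the unique invariant probability measure on $\Delta$.*

### 1.3 Method

Dong, Goldschmidt and Martin [DGM] show that a fragmentation and a coagulation reverse each other under Poisson–Dirichlet laws, and they realise both operations on one random recursive tree. Our proofs involve a similar relation, for binary splits and merges (whose duality under PD(θ) is known; see [MZZ, Pi]). We prove that the unknown limit law satisfies the duality. This forces the tree encoding a finite sample to be one of the recursive trees of [DGM].

To obtain the duality, we perform $T$ operations on a system whose sampled points lie on only $o(T/\log T)$ cycles. The law of the connections between those points is then at most $e^{o(T)}$ times a symmetric reference law. Under the reference law, the points used in the operations behave like unused points, except with probability $e^{-cT}$. So the same is true in the actual system.

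Throughout, $\Theta=\max(\theta,1/\theta)$, and "whp" means with probability tending to one.

## 2. Patterns and duality

A *pattern* on $[r]$ is a perfect matching of the $2r$ *ends* $1^-,1^+,\dots,r^-,r^+$. There are two cases.

* In the *oriented* case, $\mathcal M_r$ consists of the patterns that match every $+$ end to a $-$ end, and we put $d=1$.
* In the *unoriented* case, $\mathcal M_r$ consists of all patterns, and we put $d=2$.

In both cases $|\mathcal M_r|\le d^r r!$.

To *close* a label $i$ is to join $i^-$ to $i^+$. Closing all labels of $b$ produces cycles. Let $k(b)$ be their number and $\Pi(b)$ the resulting partition of $[r]$. For $A\subset[r]$, the pattern $b|_A$ is obtained by closing the labels outside $A$, recording which ends of $A$ are joined by paths, and renumbering $A$ in increasing order.

Permutations of the ends act on patterns. Define the transpositions
$$g_\times=(1^+\ 2^+),\qquad g_\parallel=(1^+\ 2^-).$$
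Each merges two cycles, splits one, or reroutes one.

**Lemma 3 (duality determines the law).** *Let $r\ge3$, and let $\nu$ be a law on $\mathcal M_r$ that is invariant under relabelling. Let $g=g_\times$ in the oriented case and $g=g_\parallel$ in the unoriented case. Suppose that*
$$\nu(gb)=\theta^{k(gb)-k(b)}\nu(b)\qquad(b\in\mathcal M_r).\tag{1}$$
*Then $\Pi(b)$ is distributed under $\nu$ as the partition generated by $r$ independent samples from a $\mathrm{PD}(\theta/d)$ mass partition.*

*Proof.* The function $\nu(b)\theta^{-k(b)}$ is invariant under every relabelled copy of $g$. In the oriented case these copies generate all permutations of the $+$ ends. In the unoriented case they generate all permutations of the ends, because the graph with edges $\{i^+,j^-\}$, $i\ne j$, is connected. Both actions are transitive on $\mathcal M_r$, so $\nu(b)\propto\theta^{k(b)}$.

Encode $b$ by a recursive tree on $\{0,\dots,r\}$. If $j^+$ is matched to $j^-$ in $b|_{[j]}$, give $j$ the parent $0$. If it is matched to an end of $i<j$, give $j$ the parent $i$, and record which of the $d$ possible ends was used. This datum and $b|_{[j-1]}$ determine $b|_{[j]}$: either add the pair $\{j^-,j^+\}$, or insert $j$ into the pair containing the recorded end. So the encoding is a bijection. The blocks of $\Pi(b)$ are the subtrees left on removing $0$, and $k(b)$ is the number of children of $0$.

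Under $\nu$ the parents are therefore independent, with weight $\theta$ for $0$ and weight $d$ for every other earlier vertex. This is the $(0,\theta/d)$-recursive tree. Its subtrees form a Chinese restaurant partition with parameters $(0,\theta/d)$ [DGM, Lemma 6.1], which is the claim. ∎

We use two standard facts. The first is Kingman's continuity theorem: random ranked mass partitions converge in law, in the product topology, if and only if their sampled partitions of $[r]$ converge in law for every $r$ [Be, Proposition 2.9].

The second is the Azuma–Hoeffding inequality, applied in reverse order. Suppose $|Y_j|\le1$ and, for each $j$, the vectors $(Y_j,Y_{j+1},\dots,Y_T)$ and $(-Y_j,Y_{j+1},\dots,Y_T)$ have the same law. Then
$$P\Big(\Big|\sum_{j\le T}Y_j\Big|>\varepsilon T\Big)\le2e^{-\varepsilon^2T/2}.\tag{2}$$

In both proofs we fix $r\ge3$ and $f:\mathcal M_r\to[0,1]$. Given $T$, put $R=2rT$ and divide $[R]$ into consecutive groups $A_1,\dots,A_{2T}$ of size $r$. Let $\sigma_j$ be the relabelling that exchanges $A_j$ with $A_{T+j}$, preserving the order within each.

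## 3. Proof of Theorem 2

We work in the oriented case. Represent $p(0)$ by oriented circles of total length one, and place $R$ independent uniform points on them. Their pattern matches $i^+$ to $h^-$ when point $h$ is the next point after point $i$.

At step $j\le T$, use the first two points of $A_j$ as the two picks. With the appropriate probability $q_m$ or $q_s$, exchange the arcs leaving them. The circle lengths then follow the split–merge chain.

Let $b_j$ be the pattern of all $R$ points after step $j$, and let $g_j$ be the copy of $g_\times$ on $A_j$. Then $(b_j)$ is a Markov chain. Its kernel $P_j$ moves $b$ to $g_jb$ with probability $q_s$ if this raises $k$, and with probability $q_m$ if it lowers $k$. Otherwise it stays at $b$. Each $P_j$ is reversible for the weights $\theta^{k(b)}$. Put
$$Y_j=f(b_j|_{A_j})-f(b_j|_{A_{T+j}}).$$

**Claim.** $T^{-1}\sum_jY_j\to0$ in probability.

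Fix $\varepsilon>0$. Choose $\eta>0$ with $3r\eta\le\varepsilon$ and $(2\Theta^2)^{3r\eta}\le e^{\varepsilon^2/4}$. Choose $m$ so that the $m$ largest initial circles have total length at least $1-\eta$, and let $H$ be the set of labels on those circles. Call $j$ *good* if $A_j\cup A_{T+j}\subset H$, and *bad* otherwise. The indices are bad independently, each with probability at most $2r\eta$. So whp the number $J$ of bad indices is at most $3r\eta T$.

Condition on $H$ and on the initial pattern outside $H$. Let $\mathcal O$ be the set of patterns that agree with $b_0$ on the ends outside $H$, and let $\pi(b)\propto\theta^{k(b)}1_{\mathcal O}(b)$.

The permutation $b_0|_H$ has a conjugation-invariant law and at most $m$ cycles. Its centraliser has at most $R^m$ elements, since each element is determined by the image of one point per cycle. So each value of $b_0$ has conditional probability at most $R^m/|H|!$. Each such value has $\pi$-probability at least $\Theta^{-m}/[\theta(\theta+1)\cdots(\theta+|H|-1)]$. Hence the conditional law of $b_0$ is at most $R^{O(1)}\pi$.

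For good $j$ put $\tilde P_j=P_j$. For bad $j$ put
$$\tilde P_j(b,b')=\theta^{k(b')-k(b)}\,1\{b'\in\{b,g_jb\}\}.$$
For bad $j$ we have $P_j\le\Theta\tilde P_j$, and the row sums of $\tilde P_j$ are at most $2\Theta$. Let $\tilde P$ be the probability law on paths proportional to $\pi(b_0)\prod_j\tilde P_j(b_{j-1},b_j)$. The true conditional path law is then at most
$$R^{O(1)}(2\Theta^2)^J\,\tilde P.\tag{3}$$

Write $\pi\tilde P_1\cdots\tilde P_j(b)=\theta^{k(b)}h_j(b)$. Let $\Gamma$ be the group generated by the $g_i$ and $\sigma_i$ with $i$ good. Every $h_j$ is $\Gamma$-invariant, by induction:

* $h_0$ is a multiple of $1_{\mathcal O}$, which is invariant.
* At a good step, $h_j=h_{j-1}$, by reversibility and $g_j$-invariance.
* At a bad step, $h_j(b)=h_{j-1}(b)+h_{j-1}(g_jb)$, and $g_j$ commutes with $\Gamma$.

For good $j$, the map $\sigma_j$ preserves $k$, $h_j$ and all kernels $\tilde P_i$ with $i>j$. It therefore preserves the $\tilde P$-law of $(b_j,\dots,b_T)$. It negates $Y_j$ and fixes $Y_i$ for $i>j$. So (2) applies under $\tilde P$ to the variables $Y_j1\{j\text{ good}\}$.

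By (3), when $J\le3r\eta T$, the true conditional probability that $|\sum_jY_j|>2\varepsilon T$ is at most $R^{O(1)}e^{-\varepsilon^2T/4}$. This proves the claim.

Let $\nu_j$ be the law of the pattern of $r$ fresh uniform points after step $j$. Let $P$ be the analogue of $P_1$ on $\mathcal M_r$. The points of $A_j$ are unused before step $j$, and those of $A_{T+j}$ are never used. Hence $EY_j=(\nu_{j-1}P-\nu_j)(f)$.

By the claim, every limit point $\nu$ of $T^{-1}\sum_{j\le T}\nu_j$ satisfies $\nu P=\nu$. The kernel $P$ preserves each two-point set $\{b,g_\times b\}$, and on such a set stationarity is exactly (1). Lemma 3 and Kingman's theorem give the asserted convergence. Integrating over an invariant initial law gives uniqueness, and invariance of PD(θ) is [MZZ, Theorem 3(a)]. ∎

## 4. Comparison with the random-cluster model

From now on we assume the hypotheses of Theorem 1. The links of $\omega$ define a graph on $[n]$. Let $\operatorname{comp}(\omega)$ be its number of components and $C$ its largest component, with ties broken by a fixed rule. Define
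$$\mathbb Q=\mathbb Q_\beta\propto\theta^{\operatorname{comp}(\omega)}\,\mathbb P,\qquad D(\omega)=\ell(\omega)-\operatorname{comp}(\omega)\ge0.$$
Under $\mathbb Q$ the graph is the mean-field random-cluster model. Its giant component was determined by Bollobás, Grimmett and Janson [BGJ]. We need an exponential form of their result, which is proved in Section 7.

**Proposition 4.** *Let $\beta_n\to\beta$ and $\varepsilon>0$. There is $c>0$ such that, for large $n$, with $\mathbb Q_{\beta_n}$-probability at least $1-e^{-cn}$, we have $\big||C|-zn\big|\le\varepsilon n$ and every other component has at most $\varepsilon n$ vertices.*

Let $\rho_k$ be the $\mathbb P$-probability that the links among $k$ given vertices connect them. Uniformly for $2\le k\le n$,
$$\log\rho_k=k\log(1-e^{-\beta k/n})+O(\log n).\tag{4}$$
We recall the argument of [BCS]. Exploration from vertex 1 shows that $\rho_k$ is also the probability that all vertices are reachable from 1 in the directed graph with independent arcs of probability $1-e^{-\beta/n}$. This requires every other vertex to have an incoming arc, which has probability $(1-e^{-\beta(k-1)/n})^{k-1}$. Given that event, choose one incoming arc uniformly at each such vertex. The chosen arcs form a tree rooted at 1 with probability $k^{k-2}/(k-1)^{k-1}\ge1/k$. This gives (4).

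Put $\delta=n^{-1/4}$ and call $I=[1-\delta,1]$ the *window*. Let $C_0$ be the largest component formed by the links in $[0,1-\delta)$. Let $W$ be the set of window links with both endpoints in $C_0$.

The next lemma uses the count of small splits from [S, BD].

**Lemma 5.** *For each fixed $a>0$, both $\mathbb E_{\mathbb Q}\,e^{aD(\omega)}$ and $\mathbb E_{\mathbb Q}\,e^{aD(\omega\setminus W)}$ are at most $e^{O(\sqrt n)}$.*

*Proof.* Let $F$ be the set of links whose endpoints are not connected by earlier links. Given $F$, the other links form under $\mathbb P$ a Poisson process, restricted to pairs and times at which the endpoints are already connected by $F$. The same holds under $\mathbb Q$, because $\operatorname{comp}(\omega)=n-|F|$.

Add the links in time order, and put $s=\lceil\sqrt n\rceil$. Let $D'$ count the loops of size at most $s$ that are not the only loop in their component. Then $D\le D'+n/s$, and initially $D'=0$.

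A new link merges two loops, reroutes one, or splits one. Merging and rerouting do not increase $D'$, even when two components are joined: if the merged loop is counted, so was one of its two predecessors. A split increases $D'$ by at most 2, and only if it produces a loop of size at most $s$.

For such a split, the marks of the two endpoints must lie on one loop with at most $s$ marks between them. There are at most $n(s+1)$ such pairs. Links of $F$ never split a loop. So, given $F$, these splits occur at rate at most $\beta(s+1)$. Thus $D$ is stochastically dominated by $n/s+2\,\mathrm{Poisson}(\beta(s+1))$.

The set $C_0$ is determined by $F$, and $W\cap F=\emptyset$. Deleting $W$ only restricts the conditional Poisson process further, so the same proof applies. ∎

We have $\mathbb P_\theta\propto\theta^D\mathbb Q$. The Cauchy–Schwarz and Jensen inequalities give, for every event $A$,
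$$\mathbb P_\theta(A)\le\mathbb Q(A)^{1/2}\,(\mathbb E_{\mathbb Q}\Theta^{2D})^{1/2}\,\mathbb E_{\mathbb Q}\Theta^{D}\le e^{O(\sqrt n)}\,\mathbb Q(A)^{1/2}.\tag{5}$$
This also holds for events involving extra randomness that is sampled from $\omega$ in the same way under both measures.

Every loop lies in one component. So Proposition 4 and (5) prove Theorem 1 when $z=0$. **In Sections 5 and 6 we assume $z>0$.**

## 5. Balance of orientations

This section is needed only for $u<1$. The role of balance, and its connection with exploration on a tree, come from [BKLM].

Orient each loop, and give each mark the sign $\pm1$ of the vertical direction in which it is passed. A *run* is a stretch of $K$ cyclically consecutive marks on a loop of size at least $K$. Put
$$B_K(\omega)=\sum_{\text{runs}}|\text{mean sign of the run}|.$$
This does not depend on the orientations. Adding or deleting a link cuts the loops at two points and preserves every run that avoids them. So it changes $B_K$ by at most $2K$.

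**Lemma 6.** *Let $u<1$. For every $\eta>0$ there is $K$ such that $B_K(\omega|_C)\le\eta n$ whp under $\mathbb P_\theta$.*

*Proof.* Put $\gamma=z/(1-e^{-\beta z})$, so that $\beta\gamma>1$.

*On a tree.* Take a Poisson($\beta\gamma$) Galton–Watson tree with one link per edge, with independent uniform times and independent types. Follow the loop upwards from the mark of the root. Let $\phi_K$ be the absolute mean sign of the first $K$ marks, or $0$ if the loop has size less than $K$. We show that $\phi_K\to0$ almost surely. This is clear if the tree is finite.

On entering a vertex $v$, the loop moves around the circle of $v$ in a direction $s_v\in\{\pm1\}$. At each link to a child it enters that child's subtree. If the subtree is finite, the loop covers it, returns, and continues in direction $s_v$. Measure the times of the child links from the entrance point, in direction $s_v$. These relative times are independent and uniform, and are independent of the tree and the types.

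Condition on survival. Let $v_0$ be the root, and let $v_{i+1}$ be the first child of $v_i$ met by the loop that has an infinite subtree. Consider the pieces of the loop between the first entrances to $v_i$ and $v_{i+1}$. By the branching property these pieces, described in relative times and directions, are i.i.d. and independent of the types on the ray $(v_i)$. Their mean vertical length is finite, because the finite subtrees are subcritical Galton–Watson trees.

The net vertical displacement of piece $i$ is thus $s_{v_i}w_i$, where the $w_i$ are i.i.d., integrable and independent of $(s_{v_i})$. The sequence $s_{v_i}$ changes sign independently at each step with probability $1-u>0$, so each sign has asymptotic frequency ½. By the strong law, the displacement up to any point of piece $m$ is $o(m)$. The sum of the signs of the marks passed differs from this displacement by $O(1)$. The number of marks passed is at least the number of fully covered vertices, which grows linearly in $m$. Hence $\phi_K\to0$.

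*In the unweighted model.* Consider the Poisson model on $n'=\lfloor\gamma n\rfloor$ vertices, still with rate $\beta/n$ per pair. The neighbourhood of a vertex, to any fixed radius and with its times and types, converges in total variation to that of the tree above. Almost surely, $\phi_K$ is determined by a finite neighbourhood. Each run starts at a mark in one of two directions, and the two directions are symmetric. So
$$\limsup_n\,\mathbb E B_K/n\le2\gamma\,E\phi_K.$$
Fix $K$ so that this is less than $\eta/2$.

The number of links is Poisson with mean $O(n)$. Given that number, the links are i.i.d., and replacing one changes $B_K$ by at most $4K$. The conditional mean of $B_K$ is $2K$-Lipschitz in the number of links. The bounded differences inequality and Poisson tail bounds give $P(B_K>\eta n)\le e^{-cn}$.

*In the weighted model.* Let $\mathbb P^N$ be the Poisson model on $N$ vertices, with rate $\beta/n$ per pair, conditioned to be connected. In the model on $n'$ vertices, count the components of size $N$ on which $B_K>\eta n$. Taking expectations gives
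$$\binom{n'}N\rho_N\,e^{-\beta N(n'-N)/n}\;\mathbb P^N(B_K>\eta n)\le n'e^{-cn}.$$
By (4), the prefactor equals $P(\mathrm{Bin}(n',1-e^{-\beta N/n})=N)$ up to a polynomial factor. If $N=zn+o(n)$, this binomial has mean $N+o(n)$, so the prefactor is $e^{o(n)}$. Thus $\mathbb P^N(B_K>\eta n)\le e^{-cn/2}$ for such $N$.

Under $\mathbb Q$, given the partition into components, $\omega|_C$ has law $\mathbb P^{|C|}$. By Proposition 4 and (5), there is $\varepsilon_n\to0$ such that $||C|-zn|\le\varepsilon_nn$ whp under $\mathbb P_\theta$. Apply (5) to the intersection of this event with $\{B_K(\omega|_C)>\eta n\}$. ∎

## 6. Proof of Theorem 1

If $u=1$, use oriented patterns and put $\kappa=\times$. If $u<1$, use unoriented patterns and put $\kappa=\parallel$. In both cases $u_\kappa>0$.

The Mecke formula for $\mathbb P$ gives, for $H\ge0$,
$$\mathbb E_\theta\sum_{e\in\omega}H(\omega,e)=\int\mathbb E_\theta\big[\theta^{\ell(\omega\cup e)-\ell(\omega)}H(\omega\cup e,e)\big]\,de,\tag{6}$$
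where $de$ is the Poisson intensity. By iteration, the $j$th factorial moment measure of $\mathbb P_\theta$ is at most $\Theta^j$ times that of $\mathbb P$.

### Step 1. Typical configurations

Let $S\subset W$ consist of the links that share no endpoint with another window link. Put $T=|S|$, and let $T_\kappa$ be the number of links of type $\kappa$ in $S$. Let $U=U(\omega)$ be the set of vertices of $C_0$ that meet no window link. Finally put
$$\omega'=\omega\setminus S,\qquad V=U(\omega'),\qquad\lambda=\tfrac12\beta z^2\delta n\asymp n^{3/4}.$$
The configurations $\omega$ and $\omega'$ have the same components. Under $\mathbb P_\theta$ the following hold.

* **(a)** Whp $C_0\subset C$, and each of $|C|,|C_0|,|U|,|V|$ is $zn+o(n)$.
* **(b)** $T/\lambda\to1$ and $T_\kappa/\lambda\to u_\kappa$ in $L^1$.
* **(c)** Whp $\omega'$ has at most $n^{2/3}$ loops in $C$.
* **(d)** If $u<1$, then for each $\eta>0$ there is $K$ such that $B_K(\omega'|_C)\le\eta n$ whp.

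For (a), let $J$ be the number of window links. They change the number of components by at most $J$. Under $\mathbb P$, the variable $J$ is independent of the earlier links and is Poisson with mean $O(\delta n)$. So the $\mathbb Q$-law of the graph of the earlier links has density at most $\mathbb E\Theta^J/\mathbb E\Theta^{-J}=e^{o(n)}$ with respect to the graph law under $\mathbb Q_{(1-\delta)\beta}$. Proposition 4 and (5) give the assertions about $C$ and $C_0$. Those about $U$ and $V$ follow from $\mathbb E_\theta J=O(\delta n)$.

For (b), condition on the set $F$ from Lemma 5. Under $\mathbb Q$, the number of links of type $\tau$ in $W$ is then Poisson with mean $u_\tau\beta\delta\binom{|C_0|}2/n$. A deviation of $\varepsilon\lambda$ from this mean has probability at most $e^{-cn^{3/4}}$, so (5) applies. The factorial moment bound gives
$$\mathbb E_\theta|W\setminus S|=O(n\delta^2)=O(\sqrt n),\qquad\mathbb E_\theta T^2=O(\lambda^2).$$
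Together with (a), these prove (b).

For (c), the number of loops in question is at most
$$1+D(\omega')\le1+D(\omega\setminus W)+|W\setminus S|.$$
Now use Lemma 5, (5) and the bound on $\mathbb E_\theta|W\setminus S|$. Statement (d) follows from Lemma 6, because deleting $S$ changes $B_K$ by at most $2KT=o(n)$.

### Step 2. Sampling

Let $x_1,\dots,x_m$ be distinct vertices such that no window link joins one of them to a vertex outside the list. Cut out the segments $\{x_i\}\times I$, together with the links between them. Put $i^-=(x_i,1-\delta)$ and $i^+=(x_i,1)$. The remaining arcs of the loops match these ends. We call this matching the *pattern of the list*. It is oriented if $u=1$.

Restoring a segment without a link closes its label. Restoring segments 1 and 2 joined by a single link of type $\tau$ joins their ends by the image of $\{\{1^-,1^+\},\{2^-,2^+\}\}$ under $g_\tau$.

List $S$ in time order as $e_1,\dots,e_T$, with types $\kappa_1,\dots,\kappa_T$. For $j\le T$, assign the endpoints of $e_j$, in random order, to the first two labels of $A_j$. Assign distinct uniformly chosen vertices of $U$ to all other labels in $[R]$. If $|U|<R$, set all sums below to zero. By (a) and (b), this changes their expectations by $o(\lambda)$.

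Let $b$ be the pattern of all $R$ vertices, which is the same in $\omega$ and $\omega'$. Let $b_j$ be the pattern in $\omega$ of group $A_j$ alone. Let $g$ be the product over $j\le T$ of the copies of $g_{\kappa_j}$ on $A_j$.

The pattern $b_j$ is obtained from $b$ by restoring the segments and links of all other groups. Applying the involution $g$ to this picture turns those restorations into ordinary closures. Hence
$$(gb)|_{A_j}=g_{\kappa_j}b_j,\qquad(gb)|_{A_{T+j}}=b_{T+j}\qquad(j\le T).\tag{7}$$
Put
$$Y=\sum_{j\le T:\ \kappa_j=\kappa}\big[f(g_\kappa b_j)-f(b_{T+j})\big].$$

### Step 3. A density bound

Let $\mathcal F$ be generated by $\omega'$ and by the times and types of the links in $S$. Given $\omega'$, the possible sets $S$ are exactly the sets of vertex-disjoint window links inside $V$. All of them give the same number of components. So under $\mathbb Q$, given $\mathcal F$, the sampled list is a uniform list of $R$ distinct vertices of $V$.

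Fix $\eta>0$. By Step 1 there are events $\mathcal G_n\in\mathcal F$ with $\mathbb P_\theta(\mathcal G_n)\to1$ on which (a), (c), (d) and $T\sim\lambda$ hold with deterministic error bounds. We claim that on $\mathcal G_n$,
$$\mathbb Q(b=b^*\mid\mathcal F)\le\frac{(1+\eta/z)^R\,e^{o(R)}}{|\mathcal M_R|}\qquad\text{for every }b^*\in\mathcal M_R.\tag{8}$$

Let $N=|C|$, and let $m\le n^{2/3}$ be the number of loops of $\omega'$ in $C$. Orient these loops (upwards if $u=1$), choose starting points, and list their marks one loop after another. This gives a sequence of $N$ signs.

For each loop, specify the first sampled label on it and its sign, or specify that there is none. There are at most $(2R+1)^m=e^{o(R)}$ specifications. A specification and $b^*$ together determine the order of all the labels along the sequence and all their signs, by following the matching. Therefore
$$\mathbb Q(b=b^*\mid\mathcal F)\le e^{o(R)}\,M/(|V|-R)^R,\tag{9}$$
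where $M$ is the largest number of occurrences, as a subsequence, of a sign word of length $R$. For $u=1$, the bound $M\le N^R/R!$ proves (8).

Now let $u<1$. Among the intervals of length $K$ in the sequence, all but at most $Km$ are runs. By averaging over the $K$ possible offsets, we can cut the sequence into blocks of length at most $K$ whose absolute sign sums total at most $B_K(\omega'|_C)+Km+2K$. Let $a_i\le K$ be the number of occurrences of the majority sign in block $i$, and let $a=\sum a_i$. Then
$$N/2\le a\le\tfrac12\big(N+\eta n+o(n)\big).$$

A given word has at most $\prod a_i^{k_i}$ occurrences that use exactly $k_i$ positions of block $i$ for every $i$. Sum over $(k_i)$ with $\sum k_i=R$, and put $y=R/a$. Since $Ky\to0$,
$$M\le y^{-R}\prod_i(1-a_iy)^{-1}\le(a/R)^R\exp\Big(\frac R{1-Ky}\Big)=\frac{a^R}{R!}\,e^{o(R)}.$$
Combining this with (9), $|V|\sim N\sim zn$ and $|\mathcal M_R|\le2^RR!$ proves (8).

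### Step 4. Links behave like fresh points

Fix $T$ and the types. By (7), $Y$ is a function of $gb$. If $b$ were uniform on $\mathcal M_R$, then $gb$ would be uniform too. Applying $\sigma_j$ to $gb$ negates the $j$th summand of $Y$ and fixes the others, so (2) would apply. By (8), it follows that on $\mathcal G_n$,
$$\mathbb Q(|Y|>\varepsilon T\mid\mathcal F)\le2e^{-\varepsilon^2T/2}(1+\eta/z)^{2rT}e^{o(T)}.$$
Given $\varepsilon$, take $\eta$ so small that this is at most $e^{-cn^{3/4}}$. Then (5) gives $\mathbb P_\theta(|Y|>\varepsilon T)\to0$. Since $|Y|\le T$, statement (b) yields
$$\mathbb E_\theta Y=o(\lambda).\tag{10}$$

### Step 5. The duality

Let $\nu_n$ be the $\mathbb P_\theta$-law of the pattern of $r$ distinct uniform vertices of $U$, conditioned on $|U|\ge r$. Given $\omega$, each group $A_{T+j}$ is such a sample. By (b),
$$\frac1\lambda\mathbb E_\theta\sum_{j:\kappa_j=\kappa}f(b_{T+j})=u_\kappa\,\nu_n(f)+o(1).\tag{11}$$

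For the other half of $Y$ we use (6). Let $H(\omega,e)$ be zero unless $e\in S(\omega)$, $e$ has type $\kappa$ and $|U(\omega)|\ge r-2$. In that case let it be the average of $f(g_\kappa b^*)$, where $b^*$ is the pattern of the endpoints of $e$, in random order, followed by $r-2$ distinct uniform vertices of $U(\omega)$.

A new window link $e$ belongs to $S(\omega\cup e)$ exactly when both its endpoints lie in $U(\omega)$. The total intensity of such links of type $\kappa$ is $u_\kappa\beta\delta\binom{|U|}2/n$. Divided by $\lambda$, this is bounded and tends to $u_\kappa$ in probability.

When $e$ is uniform among these links, the list of $r$ vertices is a uniform sample from $U(\omega)$. Its pattern $b^*$ is the same in $\omega$ and $\omega\cup e$, and
$$\ell(\omega\cup e)-\ell(\omega)=k(g_\kappa b^*)-k(b^*).$$
Hence (6) gives
$$\frac1\lambda\mathbb E_\theta\sum_{j:\kappa_j=\kappa}f(g_\kappa b_j)=u_\kappa\sum_{b^*\in\mathcal M_r}\nu_n(b^*)\,\theta^{k(g_\kappa b^*)-k(b^*)}f(g_\kappa b^*)+o(1).\tag{12}$$

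Take $f$ to be the indicator of a single pattern. Equations (10)–(12) show that every limit point of $(\nu_n)$ satisfies (1). Such a limit point is also invariant under relabelling, so Lemma 3 identifies the law of its partition.

By (a), sampling $r$ distinct vertices of $U$ differs by $o(1)$ in total variation from sampling $r$ independent vertices of $C$. Kingman's theorem shows that the ranked sizes of the loops in $C$, divided by $|C|$, converge to $\mathrm{PD}(\theta/d)$. Finally, $|C|/n\to z$, and by Proposition 4 and (5) every loop outside $C$ has size $o(n)$. This proves Theorem 1. ∎

## 7. Proof of Proposition 4

All estimates below are locally uniform in $\beta$, so replacing $\beta_n$ by $\beta$ costs only a factor $e^{o(n)}$.

The $\mathbb Q$-probability of having $m_k$ components of size $k$ for each $k$ is $Z^{-1}\prod_kw_k^{m_k}/m_k!$. Here $\sum km_k=n$, $Z$ is the normalising sum, and
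$$w_k=\theta\,(n/\beta)^k\,e^{\beta k^2/2n}\,\rho_k/k!.$$
Put $\psi(y)=\log\frac{\sinh(y/2)}{y/2}$, which is strictly increasing on $[0,\infty)$ with $\psi(0)=0$. Equation (4) with Stirling's formula, and a union bound over spanning trees, give respectively
$$\log w_k=k\big(1+\psi(\beta k/n)\big)+O(\log n),\qquad w_k\le n\,\frac\theta\beta\,\frac{k^{k-2}}{k!}\,e^{\beta k^2/2n}.$$
The second bound is an asymptotic equality for fixed $k$. We also use the classical identities, valid for $0<t\le1$,
$$\sum_k\frac{k^{k-1}}{k!}(te^{-t})^k=t,\qquad\sum_k\frac{k^{k-2}}{k!}(te^{-t})^k=t-\frac{t^2}2.$$

Define the continuous function
$$\Phi(x)=x+x\psi(\beta x)+\inf_{0<t\le1}\Big\{\frac\theta\beta\Big(t-\frac{t^2}2\Big)+(1-x)(t-\log t)\Big\},\qquad0\le x\le1.$$
For $x<1$ the infimum is attained at $t(x)=\min\{1,\beta(1-x)/\theta\}$.

**The unique maximiser of $\Phi$ is $z$.** For $0<x<1$ put $v=\beta x/(e^{\beta x}-1)<1$. Then $\psi(\beta x)=-\log v-\beta x/2$, and
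$$\Phi'(x)=(v-\log v)-(t(x)-\log t(x)).$$
So $\Phi'(x)$ has the sign of $t(x)-v$. This is the sign of $\beta-\Lambda(x)/x$, where
$$\Lambda(x)=\log\frac{1+(\theta-1)x}{1-x},\qquad\Lambda''(x)=\frac1{(1-x)^2}-\frac{(\theta-1)^2}{(1+(\theta-1)x)^2}.$$

If $\theta\le2$, then $\Lambda$ is strictly convex. So $\Lambda(x)/x$ increases strictly from $\theta$ to $\infty$, and the claim follows.

If $\theta>2$, then $\Lambda$ is first concave and then convex. So $\Lambda(x)/x$ decreases strictly from $\theta$ to a minimum $\beta_*$, and then increases strictly to $\infty$. For $\beta\le\beta_*$ the unique maximiser is $0$. For $\beta\ge\theta$ it is the positive root of $\Lambda(x)=\beta x$.

For $\beta_*<\beta<\theta$ there are two positive roots $x_-<x_+$. We have $\Phi(x_-)<\Phi(0)$, and the candidates for the maximum are $0$ and $x_+$. At either root, substituting $v=t(x)=\beta(1-x)/\theta$ gives
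$$\Phi(x)-\Phi(0)=G(x):=-\log(1-x)-\frac{2+(\theta-1)x}{2\theta}\Lambda(x).$$
Differentiation gives $G'(x)=\frac{\theta-1}{2\theta}\,x^2\,(\Lambda(x)/x)'$, so $G(x_+)$ increases strictly with $\beta$.

We have $\beta_c<\theta$, because $2\log q<q-1/q$ for $q=\theta-1>1$. At $\beta=\beta_c$, the point $x=(\theta-2)/(\theta-1)$ is a root with $G(x)=0$. This forces $\beta_c>\beta_*$ and $x=x_+$. So $G(x_+)$ changes sign exactly at $\beta_c$, which proves the claim.

**Upper bound.** Call a component *large* if it has more than $n^{2/3}$ vertices. There are $e^{o(n)}$ possible lists of large sizes. Fix one, with total $xn$ and largest entry $x_1n$, where $x_1=0$ if the list is empty.

The large components contribute at most $\exp\{n(x+x\psi(\beta x_1))+o(n)\}$. For the other components, the product of the factors $e^{\beta k^2/2n}$ is $e^{o(n)}$. Bounding a coefficient by its generating function shows that, for every $t\in(0,1]$, their total contribution is at most
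$$e^{o(n)}\,(te^{-t})^{-(1-x)n}\exp\Big\{n\frac\theta\beta\Big(t-\frac{t^2}2\Big)\Big\}.$$
So the total weight of the list is at most $e^{n\Psi(x,x_1)+o(n)}$, where
$$\Psi(x,x_1)=\Phi(x)-x\big(\psi(\beta x)-\psi(\beta x_1)\big).$$
On the compact set $0\le x_1\le x\le1$, this continuous function has the unique maximiser $(z,z)$.

**Lower bound.** Put $t=\beta(1-z)/\theta$. Then $t\le1$: if $z=0$ we have $\beta\le\theta$, and if $z>0$ we have $t=v<1$. Put
$$\mu_k=\frac\theta\beta\,\frac{k^{k-2}}{k!}\,(te^{-t})^k,$$
so that $\sum k\mu_k=1-z$. Take one component of size $\lfloor zn\rfloor$ if $z>0$. Take $\lfloor n\mu_k\rfloor$ components of size $k$ for $2\le k\le k_0$, and let all remaining vertices be isolated.

By Stirling's formula, $n^{-1}$ times the logarithm of the weight of this choice converges, as $n\to\infty$ and then $k_0\to\infty$, to
$$z+z\psi(\beta z)+\sum_k\mu_k\big(1+k(t-\log t)\big)=\Phi(z).$$
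Hence $Z\ge e^{n\Phi(z)-o(n)}$.

Together, the two bounds show that $(x,x_1)$ lies outside any fixed neighbourhood of $(z,z)$ with exponentially small probability. This proves Proposition 4. ∎
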